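# Large-scale solutions of the Hitchin–Simpson and Vafa–Witten equations on compact Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(E,\theta)$ be a stable Higgs bundle of any rank on a compact Kähler manifold of any dimension. Assume that the eigenvalues of $\theta$ are distinct at some point. Let $h_t$ be the Hermitian–Einstein metric of $(E,t\theta)$. We prove that, after rescaling by a constant on each component of the spectral cover, the whole family $h_t$ converges smoothly outside the discriminant as $t\to\infty$. No condition is imposed on the singularities of the spectral cover. We also identify the limit. It is a Hermitian–Einstein metric of the eigenline bundle, whose weights along the discriminant are given by an obstacle problem in a Bruhat–Tits building.

## 1 Introduction

### 1.1 Background

Let $(X,\omega)$ be a connected compact Kähler manifold of dimension $n$, and let $V$ be a Hermitian holomorphic vector bundle on $X$. A Higgs bundle will mean a holomorphic vector bundle $E$ with a section $\theta\in H^0(\operatorname{End}E\otimes V)$ whose components $\theta_a$ in local frames of $V$ commute. For a Hermitian metric $h$ with curvature $R(h)$, we put $K(h)=\sqrt{-1}\Lambda R(h)$. We put $[\theta,\theta_h^\dagger]=\sum_a[\theta_a,\theta_{a,h}^\dagger]$, using a unitary frame of $V$.

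Suppose that $(E,\theta)$ is slope stable of rank $r\ge2$. By [Hi, S1, AG], for each $t\ge1$ there is a metric $h_t$, unique up to scale, such that
$$K(h_t)+t^2[\theta,\theta^\dagger_{h_t}]=\mu\,\mathrm{id}. \tag{1.1}$$
The constant $\mu$ is determined by the slope of $E$. We normalize by $\det h_t=\det h_1$. For $V=\Omega^1_X$, (1.1) is the Hitchin–Simpson equation. For $n=2$ and $V=K_X$, it is the Vafa–Witten equation.

Let $D\subset X$ be the analytic set where two of the $r$ eigenvalues of $\theta$ coincide. **We assume that $D\ne X$.** Over $X^\circ=X\setminus D$, the eigenvalues form a covering $\pi:\Sigma\to X^\circ$, and the eigenlines form a line bundle $L$ with $\pi_*L=E$. Let $\Sigma_\alpha$ be the connected components of $\Sigma$, and let $E=\bigoplus E_\alpha$ be the corresponding decomposition on $X^\circ$. A metric $h$ of $E$ restricts to a metric $h^L$ of $L$. A metric $g$ of $L$ induces a metric $\pi_*g$ for which the eigenlines are orthogonal.

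We study the following question, which for curves is Q1 of Mochizuki and Szabó [MS].

**Question.** Does the whole family $h_t$ converge on $X^\circ$ modulo gauge transformations? What is the limit?

For $n=1$ and $r=2$, it was answered by Mazzeo–Swoboda–Weiss–Witt [MSWW] for smooth spectral curves, and by Mochizuki [M] in general. In higher rank it was studied by Collier–Li [CL] and Fredrickson [F]. Mochizuki and Szabó [MS] answered it when the spectral curve is irreducible and $E$ splits along its local branches.

For $n\ge2$, Taubes [T], He [He] and Chen [C] proved decoupling and compactness theorems. They give limits of subsequences, and they leave the limiting connection undetermined.

### 1.2 Main results

#### 1.2.1 Convergence

**Theorem 1.1.** *There are a metric $g_\infty$ of $L$ with $K(g_\infty)=\mu$, and constants $c_{t,\alpha}>0$, with the following property. For $G_t=\bigoplus c_{t,\alpha}\mathrm{id}_{E_\alpha}$,*
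$$G_t^*h_t\longrightarrow\pi_*g_\infty\qquad(t\to\infty)$$
*in the $C^\infty$-sense locally on $X^\circ$. If $\Sigma$ is connected, we may take $G_t=\mathrm{id}$.*

Hence the Chern connections converge on $X^\circ$ modulo unitary gauge, without bubbling and without passing to a subsequence. In particular, this applies to the ray through any stable $SU(2)$ Vafa–Witten solution on a Kähler surface whose Higgs field is not nilpotent.

#### 1.2.2 The limit

Put $d_D=\min\{\operatorname{dist}(\cdot,D),1/2\}$. We call a metric $g$ of $L$ *moderate* if $|\log(g/h_1^L)|\le C|\log d_D|$.

Let $Y$ be a component of $D$ of codimension one. Near a smooth point of $D$ on $Y$, take coordinates $(z,w)$ with $D=\{z=0\}$. Choose $m=m_Y$, for example $r!$, so that the eigenvalues $\lambda_1,\dots,\lambda_r$ are holomorphic on the cover $z=\zeta^m$. Let $e_i$ generate the sheaf $\ker(\theta-\lambda_i)$ there. We say that $g$ has *weights* $a_Y=(a_1,\dots,a_r)$ if, as currents,
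$$\sqrt{-1}\,\partial\bar\partial\log|e_i|_g^2\wedge\omega^{n-1}=-\mu\,\frac{\omega^n}{n}+2\pi a_i\,[\zeta=0]\wedge\omega^{n-1}. \tag{1.2}$$
The model for this condition is $|e_i|_g\sim|\zeta|^{a_i}$.

In §4 we attach to $Y$ a convex $C^1$-function $F_Y:\mathbb R^r\to\mathbb R$. It is defined algebraically from $(E,\theta)$ on a formal disc transverse to $Y$ at a very general point. We set
$$\deg_\alpha=\frac1{2\pi}\int_{\Sigma_\alpha}\bigl(K(h_1^L)-\mu\bigr)\frac{\omega^n}{n},\qquad \operatorname{vol}Y=\int_Y\omega^{n-1}.$$
The first integral is a finite Chern–Weil integral, because $L$ extends to a subbundle of the pull-back of $E$ on a resolution of the spectral cover.

A tuple $b=(b_\alpha)$ gives a vector in $\mathbb R^r$ by $b_i=b_\alpha$ when the $i$-th sheet lies in $\Sigma_\alpha$. We consider the convex function
$$\mathcal F(b)=\sum_Y\frac{\operatorname{vol}Y}{m_Y}F_Y(b)-2\sum_\alpha\deg_\alpha\cdot\, b_\alpha .$$

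**Theorem 1.2.** *The function $\mathcal F$ attains its minimum. The vectors*
$$a_Y=-\tfrac12\nabla F_Y(b)$$
*are independent of the minimizer $b$. Up to a constant factor on each $\Sigma_\alpha$, $g_\infty$ is the unique moderate solution of $K(g)=\mu$ with weights $a_Y$.*

Thus the weights depend on $\omega$ only through its cohomology class, and they do not depend on the metric of $V$.

#### 1.2.3 Special cases

**Corollary 1.3.**

1. *Suppose that the spectral cover is locally irreducible over a general point of $Y$, for example that it is normal. Let $I$ be the set of sheets through one point over it. Then $a_i=|I|^{-1}\operatorname{ord}_\zeta\bigl(\bigwedge_{i'\in I}e_{i'}\bigr)$ for $i\in I$.*
2. *Suppose that $r=2$ and that the sheets are not exchanged around $Y$, and take $m=1$. Let $k$ and $l$ be the orders of $\lambda_1-\lambda_2$ and $e_1\wedge e_2$ along $Y$. Then $a_1+a_2=l$, and $a_1$ is the point of $[0,l]$ nearest to $\frac12\bigl(l-(k+1)(b_1-b_2)\bigr)$.*

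For $n=1$, these are the weights found in [MS] and [M], respectively.

**Remark 1.4.** We do not prove a rate of convergence, and we do not treat the case $D=X$. For local estimates on curves in the latter case, see [SS].

#### 1.2.4 Outline of the proof

In §3 we show that a subsequential limit is determined by its flux through $D$. To compute the flux, we restrict $h_t$ to discs transverse to $D$.

On the circle $|\zeta|=t^{-1/x}$, the metric is governed by a point $\gamma(x)$ of a building. The Higgs field confines $\gamma(x)$ to a convex set which shrinks as $x$ grows. In §5 we show that Donaldson's functional, divided by $2\pi\log t$, is bounded below by the Dirichlet energy of $\gamma$.

Conversely, a nearly optimal path on one very general disc extends holomorphically along $D$. It gives a metric in $n$ variables whose curvature along $D$ is negligible. We compare it with $h_t$ in §6.

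The decoupling estimates in §3.2 follow [S2, M, He, C]. Matching upper and lower bounds at logarithmic order is a method from Ginzburg–Landau theory [BBH]. Non-Archimedean slopes of Donaldson's functional appear, in a different setting, in [HK].

## 2 Preliminaries

### 2.1 Hermitian metrics

We put $\tau=\log t$ and $\Delta=\sqrt{-1}\Lambda\partial\bar\partial$. Constants $C$ are independent of $t$, and $t$ is large when necessary.

We put $\mathcal N(h)=|\theta|_h^2-\sum|\lambda_i|^2$. In any unitary basis in which all $\theta_a$ are upper triangular, $\mathcal N(h)$ is the squared norm of the strictly upper triangular part. Pairing the commutator with $\operatorname{diag}(r,\dots,1)$ gives
$$0\le\mathcal N(h)\le C\,|[\theta,\theta_h^\dagger]|. \tag{2.1}$$
Let $\sigma$ be a local holomorphic frame of the determinant of a $\theta$-invariant subbundle of rank $k$. The Gauss–Codazzi formula and (1.1) give
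$$\Delta\log|\sigma|^2_{h_t}\ge-k\mu. \tag{2.2}$$
The same holds for the dual Higgs bundle, with $-\mu$ in place of $\mu$.

For metrics $k$ and $h=ke^s$, we put $\operatorname{dist}(k,h)=|s|$. In a unitary eigenbasis of $s$, with eigenvalues $s_i$, we define
$$Q_\epsilon(s)=\sqrt{-1}\sum_{i,j}\Psi_\epsilon(s_j-s_i)\,(\partial_ks)_{ij}\wedge\overline{(\partial_ks)_{ij}},$$
$$\Psi_0(x)=\frac{e^x-1-x}{x^2},\qquad\Psi_1(x)=\frac{e^x-1}{x}.$$
These $(1,1)$-forms satisfy $0\le Q_0\le Q_1$. From $R(h)-R(k)=\bar\partial(e^{-s}\partial_ke^s)$ we obtain
$$\sqrt{-1}\operatorname{tr}\bigl(s(R(h)-R(k))\bigr)=Q_1(s)-\tfrac{\sqrt{-1}}2\partial\bar\partial|s|^2. \tag{2.3}$$
The function $y\mapsto|\theta|^2_{ke^{ys}}$ is convex, and hence
$$\operatorname{tr}\bigl(s[\theta,\theta_h^\dagger]\bigr)\ge\mathcal N(h)-\mathcal N(k). \tag{2.4}$$

We use the interior estimate of Bando and Siu ([BS, Proposition 1], [JW, Appendix C]). Let $H$ be the matrix of a metric in a holomorphic frame on a ball. Then bounds for $H$, $H^{-1}$ and $K(H)$ give $W^{2,p}$-bounds for $H$ on a smaller ball, for all $p<\infty$.

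### 2.2 Donaldson's functional on a disc

Let $\mathbb D$ be the closed unit disc, with coordinate $\zeta=e^{-\ell+\sqrt{-1}\vartheta}$. Metrics on $\mathbb D$ will be continuous and smooth except for corners along finitely many circles, so that their curvatures are measures.

In a holomorphic trivialization, Donaldson's functional is $\mathcal M(h)=\int_{\mathbb D}Q_0(\log h)\ge0$. If $h=ke^s$ and $s=0$ on $\partial\mathbb D$, then (see [S1, §5], [D])
$$\mathcal M(h)-\mathcal M(k)=\int\sqrt{-1}\operatorname{tr}(sR(k))+\int Q_0(s). \tag{2.5}$$
Formulas (2.3) and (2.5) extend to metrics with corners by approximation. Together they imply
$$|\mathcal M(h)-\mathcal M(k)|\le\sup|s|\cdot\bigl(\|R(h)\|+\|R(k)\|\bigr), \tag{2.6}$$
where $\|\cdot\|$ is the total mass. Keeping only the diagonal terms of $Q_0$, we obtain
$$Q_0(s)\ge\tfrac14\bigl|\nabla|s|\bigr|^2dA. \tag{2.7}$$
If $k$ and $s$ are diagonal in a holomorphic frame, then $Q_0(s)=\frac14\sum|\nabla s_i|^2dA$.

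By [D], a smooth metric on the boundary of a disc or an annulus extends uniquely to a flat metric. For flat $k$ and $k'$, the function $\operatorname{dist}(k,k')$ is subharmonic by (2.3). So is $\log|f|_k$ for a holomorphic endomorphism $f$.

### 2.3 The building

Let $\mathbb F=\mathbb C((\zeta))$. A basis $(v_i)$ of $\mathbb F^r$ and a vector $\rho\in\mathbb R^r$ define a valuation
$$\nu\Bigl(\sum f_iv_i\Bigr)=\min_i(\operatorname{ord}f_i+\rho_i).$$
We say that the basis is adapted to $\nu$ with weights $\rho$. These valuations form the extended building $\mathcal B$ of $GL_r(\mathbb F)$.

We use the following facts [BT, P]. Any two points have a common adapted basis. In such a basis, their distance is $d(\nu,\nu')=|\rho-\rho'|$, and the geodesic interpolates the weights linearly. The space $\mathcal B$ is CAT(0). In particular [KS, §2.1], if $\bar\nu_j$ is the midpoint of $\nu_j$ and $\nu_j'$, then
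$$d(\bar\nu_0,\bar\nu_1)^2\le\tfrac12d(\nu_0,\nu_1)^2+\tfrac12d(\nu_0',\nu_1')^2-\tfrac14\bigl(d(\nu_0,\nu_0')-d(\nu_1,\nu_1')\bigr)^2. \tag{2.8}$$

For an endomorphism $f$, we put $\nu(f)=\inf_v(\nu(fv)-\nu(v))$. In an adapted basis it equals $\min(\operatorname{ord}f_{ij}+\rho_i-\rho_j)$. Hence it is concave along geodesics.

An adapted basis stays adapted under small $\zeta$-adic perturbations, so we may take it convergent.

Let $k$ be a flat metric on the punctured disc whose distance from a smooth metric is $O(1+\ell)$. Diagonalizing the monodromy, we find $k=\operatorname{diag}(|\zeta|^{2\rho_i})$ in a meromorphic frame. Thus $k$ defines $\nu_k\in\mathcal B$. As $\zeta\to0$,
$$\log|f|_k=-\nu_k(f)\,\ell+O(1),\qquad\operatorname{dist}(k,k')=2d(\nu_k,\nu_{k'})\,\ell+O(1). \tag{2.9}$$

### 2.4 Charts along the discriminant

Let $Z$ be the union of the singular locus of $D$ and its components of codimension at least two. A *chart* at a point of $D\setminus Z$ is a cover $\mathbb D\times W$ with coordinates $(\zeta,w)$, as in §1.2.2. Here $W$ is a polydisc, and all data are defined near the closure. We trivialize $E$ and $V$ holomorphically, and we put $dv=\omega^{n-1}|_{\zeta=0}$. If $n=1$, $W$ is a point.

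The sheaf $\ker(\theta-\lambda_i)$ is reflexive of rank one, and hence it has a generator $e_i$. We call $(e_i)$ the eigenframe. Its determinant is a power of $\zeta$ times a unit. Let $k_0$ be the metric for which it is orthonormal. Then $\operatorname{dist}(k_0,h_1)\le C(1+\ell)$.

## 3 Some estimates on the complement of the discriminant

### 3.1 A polynomial bound

**Lemma 3.1.** *We have $t^{1-r}h_1\le h_t\le t^{r-1}h_1$ on $X$.*

**Proof.** A stable Higgs bundle is simple, so $h_t$ is smooth in $t$ by the implicit function theorem. The trace-free self-adjoint endomorphism $\sigma=h_t^{-1}\partial_\tau h_t$ satisfies
$$\sqrt{-1}\Lambda\bar\partial\partial_{h_t}\sigma+t^2\bigl[\theta,[\theta^\dagger,\sigma]+2\theta^\dagger\bigr]=0.$$
Let $\sigma_1\ge\dots\ge\sigma_r$ be its eigenvalues, and put $f_k=\sigma_1+\dots+\sigma_k$. Where $\sigma_k>\sigma_{k+1}$, let $P$ be the projector onto the first $k$ eigenspaces. Differentiating $f_k=\operatorname{tr}(P\sigma)$ twice gives
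$$\Delta f_k=\sum_{i,j}|\sigma_i-\sigma_j|\,|(\bar\partial P)_{ij}|^2+t^2\sum_{i,j}(P_{ii}-P_{jj})(\sigma_i-\sigma_j+2)|\theta_{ij}|^2 .$$
Hence, if $\sigma_k-\sigma_{k+1}>2$, then $\Delta f_k\ge0$, with equality only if $\bar\partial P=0$ and $[P,\theta]=0$.

Fix $c>1$. Suppose that the maximum of $f_k-ck(r-k)$, over $X$ and $0\le k\le r$, is positive. It is then attained for some $0<k<r$. At any maximum point for this $k$, comparison with $k\pm1$ gives $\sigma_k-\sigma_{k+1}\ge2c$. By the strong maximum principle, $f_k$ is constant on $X$, and $P$ is a global holomorphic projector commuting with $\theta$. This contradicts stability.

Letting $c\to1$ for $k=1$ and $k=r-1$, we obtain $|\sigma_i|\le r-1$. ∎

### 3.2 Decoupling

**Lemma 3.2.** *There is $\delta>0$ such that the following holds on $X_t=\{d_D\ge t^{-\delta}\}$. The sections $(\pi_*h_t^L)^{-1}h_t-\mathrm{id}$ and $K(h_t^L)-\mu$, and all their covariant derivatives with respect to $\pi_*h_t^L$, are $O(t^{-N})$ for every $N$.*

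**Proof.** The Bochner formula gives $\Delta|\theta|^2\ge t^2|[\theta,\theta^\dagger]|^2-C|\theta|^2$. By (2.1) at a maximum point, $|\theta|_{h_t}\le C$.

Let $P$ be the projector onto an eigenline along the others. With respect to this line and its orthogonal complement, write
$$P=\begin{pmatrix}1&v\\0&0\end{pmatrix},\qquad\theta=\begin{pmatrix}\lambda&\theta''\\0&\theta'\end{pmatrix}.$$
Then $\theta''=v(\lambda-\theta')$. By the Łojasiewicz inequality, the gaps between the eigenvalues are bounded below by a power of $d_D$. Applying Cramer's rule to a suitable component of $\lambda-\theta'$, we obtain $|v|\le d_D^{-A}|\theta''|\le Cd_D^{-A}$ for some $A$.

The lower left block of $[\theta^\dagger,P]$ is $(\theta'')^\dagger$. Since $P$ is holomorphic and commutes with $\theta$, the Bochner formula gives
$$\Delta|v|^2=\Delta|P|^2\ge t^2|[\theta^\dagger,P]|^2\ge t^2d_D^{2A}|v|^2.$$
Compare $|v|^2$ with a sum of hyperbolic cosines of the coordinates, on balls of radius $t^{-\delta}/4$. For small $\delta$, we obtain $|v|\le e^{-\sqrt t}$ on $\{d_D\ge t^{-\delta}/2\}$.

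Take a ball of radius $t^{-1/4}$ centred in $X_t$. For small $\delta$, it carries holomorphic eigenvectors $e_i$ with $|e_i|_{h_1}\asymp1$. Let $e_i^\vee$ be the dual frame. Put $u=\log|e_i|^2_{h_t}$ and $u^\vee=\log|e_i^\vee|^2_{h_t}$. Then
$$\Delta u\ge-\mu,\qquad\Delta u^\vee\ge\mu,\qquad0\le u+u^\vee=\log|P|^2\le e^{-\sqrt t}.$$
Hence $u$ is within $e^{-\sqrt t}$ of the solution of $\Delta U=-\mu$ with the same boundary values. By Lemma 3.1, $|U|\le C\tau$. So the oscillation of $u$ on the concentric ball of radius $t^{-1/3}$ is bounded.

Rescale this ball to unit size, and multiply the $e_i$ by constants. The matrix $H$ of $h_t$ and its inverse are then bounded, the off-diagonal part of $H$ is $O(e^{-\sqrt t})$, and $K(H)$ is bounded. By the interior estimate, $H$ is bounded in $C^{1,\epsilon}$ on a smaller ball.

The term $[\theta,\theta_H^\dagger]$ is a smooth function of $H$ which vanishes for diagonal $H$. Suppose that $H$ is bounded in $C^{k,\epsilon}$. By interpolation, its off-diagonal part and $t^2[\theta,\theta_H^\dagger]$ are $O(t^{-N})$ in $C^{k,\epsilon'}$ for $\epsilon'<\epsilon$. Schauder estimates then bound $H$ in $C^{k+1,\epsilon'}$. The lemma follows by induction. ∎

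### 3.3 Limits of subsequences

Put $u_t=\log(h_t^L/h_1^L)$. Fix a point of each $\Sigma_\alpha$, and let $B_{t,\alpha}$ be the value of $u_t$ there. By Lemma 3.1, $b_t=-B_t/2\tau$ is bounded.

**Proposition 3.3.** *We have $|u_t-B_{t,\alpha}|\le C|\log d_D|$ on $\Sigma_\alpha$. The family $u_t-B_{t,\alpha}$ is precompact in $C^\infty_{\rm loc}(\Sigma_\alpha)$.*

**Proof.** Let $\psi\le0$ be a quasi-plurisubharmonic function with analytic singularities along $D$. By (2.2), the function
$$v_t=\log\bigl(|e|^2_{h_t}|e^\vee|^2_{h_1}\bigr)=u_t+\log|P|^2_{h_1}$$
is subharmonic on $\Sigma_\alpha$. Let $f_t$ be the sum of $A\psi$ and the maximum of $v_t$ over the sheets of $\Sigma_\alpha$. For a large fixed $A$, $f_t$ is bounded above. So it extends to $X$ with $\Delta f_t\ge-C$.

Put $B'=\sup f_t$. Green's formula gives $\int_X(f_t-B')\ge-C$. Hence $v_t-B'\le-A\psi$ everywhere, and $v_t-B'\ge-C$ at some point of a fixed compact subset of $\Sigma_\alpha$.

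By Lemma 3.2, $\Delta v_t$ is locally bounded in $C^\infty$. Since $\Sigma_\alpha$ is connected, Harnack's inequality shows that $v_t-B'$ is locally bounded. This proves the precompactness and the upper bound.

The same argument applies to the dual Higgs bundle. On $X_t$, the dual function is $-u_t-\log|P|^2_{h_1}+o(1)$, and we obtain the lower bound there. Outside $X_t$ it follows from Lemma 3.1. ∎

Thus any sequence $t\to\infty$ has a subsequence along which $e^{-B_t}h_t^L\to g$ and $b_t\to b$. We call $(g,b)$ a *limit pair*. The metric $g$ is moderate, and $K(g)=\mu$.

Take a chart. Fix an integer $S>m/\delta$, and put $\ell_*=\tau/S$. The region $\ell\le\ell_*+2$ lies over $X_t$. We define
$$p_{t,i}(w)=-\frac1{2\ell_*}\cdot\frac1{2\pi}\int_{\ell=\ell_*}\log|e_i|^2_{h_t}\,d\vartheta .$$

**Lemma 3.4.** *For a limit pair $(g,b)$, (1.2) holds with functions $a_i\in L^\infty(W)$. Along the subsequence, $p_t\to a+Sb$ weakly-$*$.*

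**Proof.** Put $y=\log|e_i|^2_{h_t}-B_{t,i}$ and $\eta=\max\{1-\ell/\ell_*,0\}$. We have $|y|\le C(1+\ell)$. On $\ell>0$,
$$\sqrt{-1}\partial\bar\partial\eta=\frac\pi{\ell_*}\cdot\bigl(\text{the probability measure on the circle }\ell=\ell_*\bigr). \tag{3.1}$$
Let $\chi$ be a test function. Pair $\Delta y=-\mu+o(1)$ with $\chi\eta$. The terms involving $d\chi$ and $d\eta$ together are $O(1/\tau)$, since $|d\eta|\le C/(\tau|\zeta|)$. We obtain
$$\int\eta y\,\sqrt{-1}\partial\bar\partial\chi\wedge\omega^{n-1}=-\mu\int\chi\frac{\omega^n}n+2\pi\int_W\chi\,(p_{t,i}-Sb_{t,i})\,dv+o(1).$$
The left side converges by dominated convergence, and $p_t$ is uniformly bounded. ∎

### 3.4 Uniqueness for given weights

We use cut-off functions $\eta_\epsilon$ which vanish near $Z$, equal $1$ outside its $\epsilon$-neighbourhood, and satisfy $|\nabla\eta_\epsilon|^2+|\nabla^2\eta_\epsilon|\le C\epsilon^{-2}$. This neighbourhood has volume $O(\epsilon^4)$. By Hölder's inequality,
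$$\int|\log d_D|^2\bigl(|\nabla\eta_\epsilon|^2+|\nabla^2\eta_\epsilon|\bigr)\longrightarrow0. \tag{3.2}$$

**Lemma 3.5.** *Two moderate solutions of $K(g)=\mu$ with the same weights in all charts differ by a constant factor on each $\Sigma_\alpha$.*

**Proof.** The logarithm $f$ of their ratio is harmonic on $\Sigma$, and $f=O(|\log d_D|)$. For compactly supported $\eta$,
$$\int\eta^2|\nabla f|^2\le4\int f^2|\nabla\eta|^2. \tag{3.3}$$
In a chart, write a branch of $f$ as $f'+f''$, where $f'$ is its average over the deck group of $z=\zeta^m$. The weights agree, so $f'$ is weakly harmonic across $z=0$ on $X$. Hence it is smooth.

The function $f''$ has mean zero on each circle $|\zeta|=\text{const}$. Thus, for $\eta$ independent of $\vartheta$,
$$\int\eta^2|f''|^2|z|^{-2}\le C\int\eta^2|\nabla f''|^2 .$$
Apply (3.3) to $f''$ with $\eta=\chi|z|^\epsilon$, where $\chi$ is a cut-off function independent of $\vartheta$. This is allowed because $f''$ has logarithmic growth. We obtain
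$$\int\eta^2|f''|^2|z|^{-2}\le C+C\epsilon^2\int\eta^2|f''|^2|z|^{-2},$$
with finite integrals. Absorbing the last term and letting $\epsilon\to0$, we see that $|f''|^2|z|^{-2}$ is locally integrable.

Now apply (3.3) on $\Sigma$ to the product of $\eta_\epsilon$ and a logarithmic cut-off function along $D$. By the above, the contribution of the latter tends to zero. Then (3.2) gives $\nabla f=0$. ∎

## 4 An obstacle problem

### 4.1 Definition

Fix a chart. Put $\varphi=\zeta^m\theta$, with eigenvalues $\xi_i=\zeta^m\lambda_i$. Let $n_{ii'}\ge1$ be the order of $\xi_i-\xi_{i'}$ along $\zeta=0$. We take $S$ larger than all $n_{ii'}$ with $i\ne i'$.

Let $\mathcal R\subset\mathcal O(W)$ be the countable $\mathbb Q$-algebra generated by the Laurent coefficients in $\zeta$ of the $\xi_i$, of the matrix of the eigenframe, and of its inverse. We call $w$ *very general* if no non-zero element of $\mathcal R$ vanishes at $w$. Almost every point is very general.

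Fix such a point, and consider the building $\mathcal B$ of $E\otimes\mathbb F$ on the slice through it. Let $\nu_E$ be the valuation with weights zero in a holomorphic frame of $E$. Let $\nu_p$ be the valuation with weights $p\in\mathbb R^r$ in the eigenframe.

For $x\ge1$, the condition $n_{ii'}\ge x$ is an equivalence relation on the sheets. We call its classes *$x$-clusters*. Let $P_I$ be the spectral projector of a cluster $I$. We define
$$\mathcal K(x)=\bigl\{\nu\ \big|\ \nu(P_I)\ge0\ \text{ and }\ \nu\bigl((\varphi-\xi_i)P_I\bigr)\ge x\ \text{ for all $x$-clusters }I\text{ and }i\in I\bigr\}.$$
The second condition is imposed on each component of $\varphi$. The sets $\mathcal K(x)$ are convex, and they decrease as $x$ increases. We have $\nu_E\in\mathcal K(1)$ and $\mathcal K(S)=\{\nu_p\mid p\in\mathbb R^r\}$.

For $N\ge1$, put $x_0=0$, and let $1=x_1<\dots<x_J=S$ be spaced by $2^{-N}$. A *chain of level $N$* is a sequence $\gamma=(\gamma_j)$ with $\gamma_0=\nu_E$ and $\gamma_j\in\mathcal K(x_j)$ for $j\ge1$. We write $\gamma_J=\nu_{p(\gamma)}$, and we set
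$$\mathcal E(\gamma)=\sum_{j=0}^{J-1}\frac{d(\gamma_j,\gamma_{j+1})^2}{x_{j+1}-x_j},\qquad F_N(\beta)=\inf_\gamma\bigl(\mathcal E(\gamma)-2\beta\cdot p(\gamma)\bigr)+S|\beta|^2 .$$
Deleting points of a chain does not increase $\mathcal E$, so $F_N$ increases with $N$. We put $F=\lim F_N$.

The function $F$ does not depend on $S$. Indeed, if $S$ is increased, the additional part of an optimal chain is a straight line in $\mathbb R^r$ with velocity $\beta$. For each $Y$, we choose one chart and write $F_Y$ for its function $F$.

**Lemma 4.1.** *$F$ is finite and convex, and $F-S|\beta|^2$ is concave. In particular, $F$ is $C^1$.*

**Proof.** The chain with $\gamma_j=\nu_p$ for all $j\ge1$ gives an upper bound independent of $N$. The inequality
$$\sqrt{S\,\mathcal E(\gamma)}\ge d(\nu_E,\gamma_J)\ge|p(\gamma)|-C \tag{4.1}$$
gives a lower bound. The function $F_N-S|\beta|^2$ is an infimum of affine functions, so it is concave.

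Let $\bar\gamma$ be the midpoint of two chains $\gamma,\gamma'$, with end weights $p,p'$. It is a chain. By (2.8) and the Cauchy–Schwarz inequality,
$$\mathcal E(\bar\gamma)\le\tfrac12\mathcal E(\gamma)+\tfrac12\mathcal E(\gamma')-\frac{|p-p'|^2}{4S}.$$
Hence the value of $\mathcal E-2\beta\cdot p+S|\beta|^2$ at $(\bar\gamma,\frac12(\beta+\beta'))$ is at most the mean of its values at $(\gamma,\beta)$ and $(\gamma',\beta')$, minus $|p-p'-S(\beta-\beta')|^2/4S$. So $F_N$ is convex. Both properties pass to the limit. ∎

### 4.2 Extension along the discriminant

Let $\gamma$ be a chain, and put $y_j=\max\{x_j,1\}$. Both $\gamma_j$ and $\gamma_{j+1}$ lie in $\mathcal K(y_j)$, so they split along the $y_j$-clusters. Hence they have a common adapted basis $v^j$ which is subordinate to these clusters. We may assume that $v^j$ is a Laurent polynomial matrix in the eigenframe, and that $\gamma_0$ has weights zero in $v^0$.

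Let $\rho^j(x)$ be the affine function whose values at $x_j$ and $x_{j+1}$ are the weights of $\gamma_j$ and $\gamma_{j+1}$ in $v^j$. For fixed $\rho^j$, the following conditions express that block diagonal matrices $v^j$ define a chain with these weights.

- Each $\det v^j$ has a prescribed order.
- Consider the list consisting of the frame of $E$, the bases $v^0,\dots,v^{J-1}$, and the eigenframe. The transition matrices between consecutive members, and their inverses, have entries of at least prescribed orders.
- The matrices of $(\varphi-\xi_i)P_I$ in $v^j$, for the $y_j$-clusters $I$, have entries of at least prescribed orders.

A *model* of $\gamma$ near $w_0\in W$ is a choice of such matrices, with coefficients holomorphic in $w$ near $w_0$, which satisfy these conditions identically. The leading coefficients of the determinants are required to be nowhere zero.

**Lemma 4.2.** *A chain on one very general slice has a model near every very general point. The function $F$ is independent of the very general slice, and it is unchanged if $w$ is replaced by $w+cz$ with $c\in\mathbb C^{n-1}$.*

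**Proof.** Take as unknowns the coefficients of the $v^j$ and the inverses of the leading coefficients of their determinants. The conditions are finitely many polynomial equations over $\mathcal R$. They define a finitely generated $\mathcal R$-algebra $\mathcal S$.

The chain gives a homomorphism $\mathcal S\to\mathbb C$ which is injective on $\mathcal R$. Hence $\mathcal S\otimes\operatorname{Frac}\mathcal R\ne0$. By the Nullstellensatz, the equations have a solution in a finite extension of $\operatorname{Frac}\mathcal R$. After inverting one non-zero element of $\mathcal R$, the solution is polynomial in a root of a monic polynomial with invertible discriminant. This root has a holomorphic branch near any very general point.

A model restricts to a chain with the same $\mathcal E$ and $p$ on all nearby very general slices, in either coordinate system. By symmetry, the functions $F_N$ all agree. ∎

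## 5 Donaldson's functional on a transverse disc

For a metric $H$ on a slice, we put
$$\mathcal P_t(H)=t^2\int|\zeta|^{2m}\mathcal N(H)\,d\ell\,d\vartheta .$$
Up to bounded factors, $|\zeta|^{2m}\mathcal N(H)$ is the squared norm of the strictly upper triangular part of $\varphi$.

### 5.1 A lower bound

**Proposition 5.1.** *Let $H_t$ be a sequence of metrics on a very general slice, with $t\to\infty$. Assume that $H_t=k_0$ on $\partial\mathbb D$, that $\operatorname{dist}(H_t,k_0)\le C(\tau+\ell)$, and that the eigenframe is orthogonal on the circle $\ell=\ell_*$. Define $p_t$ from $H_t$ as in §3.3. Then, for any $c>0$ and $\beta\in\mathbb R^r$,*
$$\liminf\Bigl(\frac{\mathcal M(H_t)+c\,\mathcal P_t(H_t)}{2\pi\tau}-2\beta\cdot p_t\Bigr)\ge F(\beta)-S|\beta|^2.$$

**Proof.** Passing to a subsequence, we may assume that the left side is a finite limit and that $p_t\to p$. Then $\mathcal P_t(H_t)\le C\tau$. Fix a level $N$. We shall construct a chain $\gamma$ with $p(\gamma)=p$ and $\liminf\mathcal M(H_t)/2\pi\tau\ge\mathcal E(\gamma)$, which is enough.

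*Step 1. The points $\gamma_j$.* Put $\Theta=1+t|\zeta|^m\mathcal N(H_t)^{1/2}$. For $0<j<J$, choose $\ell_j\in[\tau/x_j,\tau/x_j+1]$ such that the mean of $\Theta^2$ on the circle $\ell=\ell_j$ is at most $C\tau$. Put $\ell_J=\ell_*$ and $\ell_0=\infty$.

For $j\ge1$, let $k^j_t$ be the flat metric on $0\le\ell\le\ell_j$ with the boundary values of $H_t$. Let $k^0_t$ be the flat metric on $\mathbb D$ with boundary value $k_0$.

By the maximum principle, $\operatorname{dist}(k^j_t,k_0)\le C\ell$. Along a subsequence, $k^j_t$ converges on the punctured disc to a flat metric $k^j$, which defines $\gamma_j\in\mathcal B$. Clearly $\gamma_0=\nu_E$. The metric $k^J_t$ is diagonal, and the logarithms of its entries are harmonic with circle means $-2\ell p_t$. Hence $\gamma_J=\nu_p$.

*Step 2. The constraints.* Let $0<j<J$. On the circle $\ell=\ell_j$, we have $|\zeta|^{x_j}\asymp t^{-1}$. So the eigenvalues of $\varphi$ in one $x_j$-cluster differ by $O(t^{-1})$, and different clusters are at distance $\gg t^{-1}$. The same holds for a fixed generic linear combination of the components of $\varphi$.

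In a unitary triangularizing basis, the nilpotent part of $\varphi$ is $O(\Theta/t)$. Expand the resolvent of this combination in a finite Neumann series, and integrate over a circle of radius $C/t$ around a cluster $I$. This gives the first of the estimates
$$|P_I|_{H_t}\le C\Theta^{r-1},\qquad|(\varphi-\xi_i)P_I|_{H_t}\le Ct^{-1}\Theta^r\quad(i\in I).$$
The second follows by choosing a triangularizing basis which begins with a basis of $\operatorname{Im}P_I$.

Therefore the circle means of the logarithms of these norms are at most $O(\log\tau)$ and $-x_j\ell_j+O(\log\tau)$. For the metric $k^j_t$, these circle means are convex in $\ell$ and bounded above at $\ell=0$. In the limit, they are at most $C$ and $C-x_j\ell$ for every fixed $\ell$. By (2.9), $\gamma_j\in\mathcal K(x_j)$.

*Step 3. The energy.* Let $H^j$ be equal to $k^j_t$ for $\ell\le\ell_j$ and to $H_t$ for $\ell\ge\ell_j$. By (2.5), $\mathcal M(H_t)\ge\mathcal M(H^J)$. Also $\mathcal M(H^0)\ge0$.

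Let $f(\ell)$ be the circle mean of $\operatorname{dist}(H^j,H^{j+1})$. It vanishes at $0$, and at $\ell_j$ if $j>0$. The metric $H^j$ is flat where the two metrics differ. By (2.5) and (2.7),
$$\mathcal M(H^{j+1})-\mathcal M(H^j)\ge\frac\pi2\int f'(\ell)^2d\ell\ge\frac\pi2\Bigl(\frac{f(\ell_{j+1})}{\ell_{j+1}}\Bigr)^2\frac1{\ell_{j+1}^{-1}-\ell_j^{-1}} .$$
On $[0,\ell_{j+1}]$ both metrics are flat, so $f$ is convex. Thus $f(\ell_{j+1})/\ell_{j+1}\ge f(\ell)/\ell$ for each fixed $\ell$. Letting $t\to\infty$ and then $\ell\to\infty$, we obtain from (2.9)
$$\liminf f(\ell_{j+1})/\ell_{j+1}\ge2d(\gamma_j,\gamma_{j+1}).$$
Finally, $\tau(\ell_{j+1}^{-1}-\ell_j^{-1})\to x_{j+1}-x_j$. Summing over $j$ proves the claim. ∎

### 5.2 Test metrics

**Proposition 5.2.** *Let $\gamma$ be a chain of level $N$ with a model near $w_0$. Put $p=p(\gamma)$, $\kappa=1+2^{1-N}$ and $\ell_j=\kappa\tau/x_j$. There are a neighbourhood $W_0$ of $w_0$ and smooth metrics $k_t$ on $\mathbb D\times W_0$ such that the following hold uniformly on $W_0$.*

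1. *On $\ell\le\ell_J$, $k_t$ is diagonal in the eigenframe and independent of $t$. It equals $k_0$ near $\ell=0$, and $|e_i|_{k_t}=|\zeta|^{p_i}$ for $1\le\ell\le\ell_J$. Moreover, $\operatorname{dist}(k_t,h_1)\le C\tau$ everywhere.*
2. *The curvature of $k_t$ is supported in $\ell\le1$ and the annuli $\ell_j\le\ell\le\ell_j+1$ $(1\le j\le J)$. Its components with respect to $\zeta\partial_\zeta$ and $\partial_w$ are bounded.*
3. *$\mathcal P_t(k_t)\to0$.*
4. *On each slice, $\mathcal M(k_t)=2\pi\kappa\tau\,\mathcal E(\gamma)+O(1)$.*

**Proof.** Put $T=\kappa\tau$. Let $k[j,x]$ be the metric for which $v^j$ is orthogonal and $|v^j_i|=|\zeta|^{\rho^j_i(x)}$. On $\ell\le\ell_J$, define $k_t$ as in (1). On $\ell_{j+1}\le\ell\le\ell_j$, use $k[j,T/\ell]$.

The function $\ell\rho^j(T/\ell)$ is affine in $\ell$, and $v^j$ is holomorphic in $(\zeta,w)$. So each piece is flat in all variables. The innermost piece is constant in the holomorphic frame $v^0$, and hence it is smooth at $\zeta=0$.

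Near $\ell=\ell_j$, two adjacent pieces are mutually bounded, because both frames are adapted to $\gamma_j$. Normalize the frames by constants so that they have lengths comparable to $1$ there. Their transition matrix is then holomorphic and bounded, with bounded inverse. By Cauchy's estimates, its derivatives with respect to $\zeta\partial_\zeta$ and $\partial_w$ are bounded. We join the two Hermitian forms by a partition of unity on $\ell_j\le\ell\le\ell_j+1$. This proves (1) and (2).

On the $j$-th piece, including the joining annulus, the $y_j$-clusters are orthogonal, and $|(\varphi-\xi_i)P_I|\le C|\zeta|^{y_j}$. Hence $|\zeta|^{2m}\mathcal N(k_t)\le C|\zeta|^{2y_j}$. Since $x_{j+1}/y_j\le1+2^{-N}<\kappa$, this piece contributes at most
$$Ct^2\exp(-2Ty_j/x_{j+1})=o(1)$$
to $\mathcal P_t$. This proves (3).

For (4), let $0\le j<J$. We define two metrics which equal $k_t$ on $\ell\ge\ell_j$. On $\ell\le\ell_j$, they are
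$$H_j^+=k[j,x_j],\qquad H_{j+1}^-=k\bigl[j,\min\{T/\ell,x_{j+1}\}\bigr].$$
Outside a small fixed disc, we deform them to $k_0$ independently of $t$. Put $H_J^+=k_t$. The metric $H_0^+$ is independent of $t$.

The metrics $H_j^-$ and $H_j^+$ are mutually bounded, and their curvatures have bounded mass. By (2.6), $\mathcal M(H_j^+)-\mathcal M(H_j^-)=O(1)$.

On the small disc, $H_{j+1}^-=H_j^+e^s$, where $s$ is diagonal in $v^j$ and piecewise affine in $\ell$. It equals $-2\ell(\rho^j(x_{j+1})-\rho^j(x_j))$ for $\ell\le\ell_{j+1}$. It then goes affinely to zero at $\ell_j$, or stays constant if $j=0$. By (2.5),
$$\mathcal M(H_{j+1}^-)-\mathcal M(H_j^+)=\frac\pi2\int|s'(\ell)|^2d\ell+O(1)=2\pi T\,\frac{d(\gamma_j,\gamma_{j+1})^2}{x_{j+1}-x_j}+O(1).$$
Summing over $j$ gives (4). ∎

## 6 Large-scale solutions on compact Kähler manifolds

### 6.1 The weights of a limit

**Proposition 6.1.** *Let $(g,b)$ be a limit pair. In any chart, the function $a$ of Lemma 3.4 equals the constant $-\frac12\nabla F(b)$ almost everywhere.*

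**Proof.** Let $w_0$ be a very general Lebesgue point of $a$. Replace $w$ by $w+cz$ so that the slice through $(0,w_0)$ is orthogonal to $D$ in $X$ at that point. We shrink the chart and rescale $\zeta$ if necessary. This changes neither $a$ nor, by Lemma 4.2, $F$.

Take a chain $\gamma$ of level $N$, a model near $w_0$, and the metrics $k_t$ of Proposition 5.2. Below, $C_\gamma$ denotes constants which may depend on the model, but not on $t$, $\epsilon$ or $\chi$.

*Step 1. A modification of $h_t$.* First replace $h_t$ by $\pi_*h_t^L$ on $\ell\le\ell_*+1$, interpolating on $\ell_*+1\le\ell\le\ell_*+2$. By Lemma 3.2, (1.1) still holds up to a bounded error.

Next, with $\eta$ as in Lemma 3.4, replace $\log|e_i|^2$ by $\log|e_i|^2-B_{t,i}\eta$. By Proposition 3.3, the new functions are $O(1+\ell)$ on $\ell\le\ell_*$, and they are bounded in $C^\infty$ on compact subsets of $\zeta\ne0$. Finally, multiply them by a fixed cut-off function which vanishes near $\ell=0$ and equals $1$ for $\ell\ge1$.

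Let $H_t$ be the resulting metric. It satisfies the hypotheses of Proposition 5.1 on each very general slice, with the same $p_t$ as $h_t$. Its curvature satisfies
$$\sqrt{-1}R(H_t)\wedge\omega^{n-1}=\bigl(-t^2[\theta,\theta^\dagger_{H_t}]+O(1)\bigr)\frac{\omega^n}n+\operatorname{diag}(B_{t,i})\sqrt{-1}\partial\bar\partial\eta\wedge\omega^{n-1}. \tag{6.1}$$
Write $H_t=k_te^s$. Then $s=0$ near $\ell=0$, and $|s|\le C_\gamma\min\{\tau,1+\ell\}$. On the circle $\ell=\ell_*$, $s$ is diagonal, with mean $-2\ell_*(p_t-p(\gamma))$.

*Step 2. An integral inequality.* Let $\chi(w)\ge0$ be smooth and supported near $w_0$, with $\int\chi\,dv=1$. Multiply (2.3) by $\chi\,\omega^{n-1}$ and integrate over the chart. We have
$$\int\chi\,\partial\bar\partial|s|^2\wedge\omega^{n-1}=\int|s|^2\,\partial\bar\partial\chi\wedge\omega^{n-1}=O(1).$$
The bounded term in (6.1) also contributes $O(1)$. We use (2.4) and Proposition 5.2(3) for the commutator. We use (3.1) and $B_t=-2\tau b_t$ for the last term of (6.1). This gives
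$$\int\chi\bigl(\sqrt{-1}\operatorname{tr}(sR(k_t))+Q_1(s)\bigr)\wedge\omega^{n-1}+c\int\chi\,\mathcal P_t(H_t)\,dv\le4\pi\tau\int\chi\,b\cdot(p_t-p(\gamma))\,dv+o(\tau) \tag{6.2}$$
for some $c>0$.

*Step 3. Reduction to slices.* Put
$$I(w)=\int_{\mathbb D\times\{w\}}\sqrt{-1}\operatorname{tr}(sR(k_t)).$$
By Proposition 5.2(2), $|I(w)|\le C_\gamma\tau$. On the joining annuli, $|\zeta|$ is at most a negative power of $t$. Hence the other components of $R(k_t)$, and the variation of $\omega$ in $\zeta$, contribute $o(1)$ there. The region $\ell\le1$ contributes $O(1)$. So the first term of (6.2) equals $\int\chi I\,dv+O(1)$.

Let $\epsilon>0$. Near $(0,w_0)$, the form $\omega$ is close to a product metric in $(z,w)$. Since $Q_1\ge Q_0\ge0$, on a small neighbourhood we have
$$Q_1(s)\wedge\omega^{n-1}\ge(1-\epsilon)\,Q_0(s)|_{\rm slice}\wedge dv .$$
On the rest of each slice, the integral of $Q_0(s)$ is $O(1)$.

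Take the support of $\chi$ sufficiently small. Then (2.5), Proposition 5.2(4) and (6.2) give
$$\int\chi\,\frac{\mathcal M(H_t)+c\,\mathcal P_t(H_t)}{2\pi\tau}\,dv\le\kappa\,\mathcal E(\gamma)+2\int\chi\,b\cdot(p_t-p(\gamma))\,dv+C_\gamma\epsilon+o(1).$$

*Step 4. Conclusion.* Put $G(\beta)=F(\beta)-S|\beta|^2$ and $p_\infty=a+Sb$. Subtract $2\int\chi\,\beta\cdot p_t\,dv$ from both sides. By Proposition 5.1, Fatou's lemma and Lemma 3.4,
$$G(\beta)\le\kappa\,\mathcal E(\gamma)-2b\cdot p(\gamma)-2(\beta-b)\cdot\int\chi\,p_\infty\,dv+C_\gamma\epsilon .$$
Let $\chi$ concentrate at $w_0$, and let $\epsilon\to0$.

Now choose $\gamma$ of level $N$ with $\mathcal E(\gamma)-2b\cdot p(\gamma)\le G(b)+1/N$. By (4.1), $\mathcal E(\gamma)$ is bounded independently of $N$. As $N\to\infty$, we have $\kappa\to1$. Therefore
$$G(\beta)\le G(b)-2(\beta-b)\cdot p_\infty(w_0)\qquad\text{for all }\beta\in\mathbb R^r.$$
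Since $G$ is differentiable, $\nabla G(b)=-2p_\infty(w_0)$. This means $\nabla F(b)=-2a(w_0)$. ∎

### 6.2 Proof of Theorems 1.1 and 1.2

Let $(g,b)$ be a limit pair. By Proposition 6.1, its weights are locally constant on $Y\setminus Z$, as functions on the local sheets. Because $Y\setminus Z$ is connected, they are determined by their value $a_Y=-\frac12\nabla F_Y(b)$ in the chosen chart.

Let $\Phi_\alpha$ be the sum of $\log(g/h_1^L)$ over the sheets of $\Sigma_\alpha$. It is a function on $X^\circ$ of logarithmic growth. In a chart, $\log|e_i|^2_{h_1}$ has analytic singularities of codimension at least two, so its Laplacian has no mass on $\zeta=0$. By (1.2), on $X\setminus Z$ we have
$$\sqrt{-1}\partial\bar\partial\Phi_\alpha\wedge\omega^{n-1}=\sum_{\text{sheets of }\Sigma_\alpha}\bigl(K(h_1^L)-\mu\bigr)\frac{\omega^n}n+2\pi\sum_Y\frac1{m_Y}\sum_{i\in\alpha}a_{Y,i}\,[Y]\wedge\omega^{n-1}.$$
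Pairing with $\eta_\epsilon$ and using (3.2), we obtain
$$\deg_\alpha+\sum_Y\frac{\operatorname{vol}Y}{m_Y}\sum_{i\in\alpha}a_{Y,i}=0 .$$
This says that $\partial\mathcal F/\partial b_\alpha=0$ for all $\alpha$. Since $\mathcal F$ is convex, $b$ is a minimizer.

Let $b'$ be another minimizer. Then each $F_Y$ is affine on the segment from $b$ to $b'$. So its supporting hyperplane at $b$ also supports it at $b'$, and $\nabla F_Y(b)=\nabla F_Y(b')$. Hence all limit pairs have the same weights.

By Lemma 3.5 and the normalization at the base points, they all have the same metric $g=g_\infty$. By Proposition 3.3, the whole family $e^{-B_t}h_t^L$ converges to $g_\infty$. Lemma 3.2 then gives the convergence in Theorem 1.1, with $c_{t,\alpha}=e^{-B_{t,\alpha}/2}$.

If $\Sigma$ is connected, the condition $\det h_t=\det h_1$ forces $B_t$ to converge, so $h_t$ itself converges. The uniqueness in Theorem 1.2 is Lemma 3.5. ∎

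### 6.3 Proof of Corollary 1.3

(1) Near a general point of $Y$, the bundle $E$ is the direct sum of its generalized eigenbundles $E_I$. Let $\sigma$ be a frame of $\det E_I$, and let $\sigma^\vee$ be the dual frame. Consider
$$\log|\sigma|^2_{h_t}-\sum_{i\in I}B_{t,i},\qquad\log|\sigma^\vee|^2_{h_t}+\sum_{i\in I}B_{t,i}.$$
By (2.2), their Laplacians are bounded below. By Lemmas 3.1 and 3.2 and Proposition 3.3, they are $O(|\log d_D|)$. So they converge in $L^1$, and their limits are opposite functions.

Hence the Laplacian of the limit has no mass on $Y$. This gives $\sum_{i\in I}a_i=\operatorname{ord}_\zeta\bigwedge_{i\in I}e_i$. The monodromy permutes $I$ transitively, so these weights are equal.

(2) Put $k'=k+1=n_{12}$. Then $\mathcal K(k')=\{\nu_p\}$. By the concavity in §2.3, the geodesic from $\nu_E$ to $\nu_p$, parametrized by $[0,k']$, satisfies all the constraints. Hence
$$F(\beta)=\min_p\Bigl(\frac{d(\nu_E,\nu_p)^2}{k'}-2\beta\cdot p\Bigr)+k'|\beta|^2,$$
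and $a=p-k'b$, where $p$ is the minimizer for $\beta=b$.

After multiplying $e_2$ by a unit, $E$ has the frames $\bigl(e_i,\zeta^{-l}(e_1-e_2)\bigr)$ for $i=1,2$. Such a frame is adapted to $\nu_p$ when $p_i=\max\{p_1,p_2\}$. Writing $p=(c+\frac l2+y,\,c+\frac l2-y)$, we find
$$d(\nu_E,\nu_p)^2=2c^2+2\bigl(\tfrac l2+|y|\bigr)^2.$$
The minimum is attained at
$$c=\tfrac12k'(b_1+b_2),\qquad y=\tfrac12\operatorname{sign}(b_1-b_2)\max\{k'|b_1-b_2|-l,\,0\}.$$
The claimed formula follows. ∎
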